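\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cV}{{\mathcal{V}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\NN}{{\mathbb{N}}}
\newcommand{\AAA}{\mathsf{A}}
\newcommand{\SSS}{\mathsf{S}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\hgt}{\operatorname{ht}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[The Largest Modular Representations of Symmetric Groups]
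{The Largest Irreducible Modular Representations\\ of Symmetric and Alternating Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we show that the largest degree of an irreducible
$p$-modular representation of the symmetric or alternating group of degree $n$
is $\sqrt{n!}\,\gam_p^{\,n/2+o(n)}$ for a constant $\gam_p$, and that
$1-\gam_p$ lies between $p^{-3}/14$ and $p^{-3}$. The proof rests on a positive
integral formula for a family of irreducible modular characters which is large
enough to approximate all the others.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a finite group and $p$ a prime. Write $b(G)$ for the largest degree
of an irreducible complex representation of $G$, and $b_p(G)$ for the largest
degree of an irreducible representation over $\overline\F_p$. Then
$b_p(G)\le b(G)\le|G|^{1/2}$, and one would like to know the true size of these
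numbers when $G$ is simple.

For groups of Lie type the question was answered by M.~Larsen, G.~Malle and
P.~H.~Tiep \cite[Theorems 1.2 and 1.3]{LMT}: both $b(G)$ and $b_p(G)$ agree
with the degree of the Steinberg character, up to a factor which is
polylogarithmic in the rank. For symmetric and alternating groups,
A.~M.~Vershik and S.~V.~Kerov \cite{VK} showed that
$\log(\sqrt{n!}/b(\SSS_n))$ has order of magnitude $\sqrt n$, and
A.~Aggarwal and D.~Elboim \cite{AE} have recently proved that it is asymptotic
to a constant times $\sqrt n$.

This leaves $b_p(\AAA_n)$, or equivalently $b_p(\SSS_n)$, as the two differ
by a factor of at most $2$. The results on $b(\SSS_n)$ start from the hook
length formula, whereas no comparable formula is known for the modular degrees.
General lower bounds for these degrees are given in \cite{KMT}, and the shape of
the $p$-regularization of a typical partition is found in \cite{R}. Rough bounds
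for $b_p(\SSS_n)$ can be had from the characters of defect zero, and from the
variational principle of \cite{LS} and \cite{VK} applied to $p$-regular
partitions, but they differ by a factor exponential in $n$. Our main result is
that there is a well-defined exponential rate:

\begin{thm}   \label{main1}
 For every prime $p$, the limit
 $$\gam_p:=\lim_{n\to\infty}\left(\frac{b_p(\SSS_n)^2}{n!}\right)^{1/n}
   =\lim_{n\to\infty}\left(\frac{b_p(\AAA_n)^2}{n!}\right)^{1/n}$$
 exists.
\end{thm}

We do not have a closed formula for $\gam_p$, even for $p=2$. However, we can
determine its distance from $1$ up to an absolute constant:

\begin{thm}   \label{main2}
 For every prime $p$,
 $$\frac1{14p^3}<1-\gam_p<\frac1{p^3}.$$
\end{thm}

Thus, in contrast to the groups of Lie type, passing to characteristic $p$
divides the largest degree by $\exp((c_p+o(1))n/p^3)$, where $c_p$ lies between
two positive absolute constants. Since $\SSS_n$ has $e^{O(\sqrt n)}$ irreducible
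representations in characteristic $p$, all realizable over $\F_p$, we also obtain:

\begin{cor}
 The Jacobson radical of $\F_p\SSS_n$ has codimension $n!\,\gam_p^{\,n+o(n)}$.
\end{cor}

The following result takes the place of the hook length formula. Let $L(\la)$
be the simple polynomial module of highest weight $\la$ for the general linear
group over $\overline\F_p$. For $p$-restricted $\la$, let $D_\la$ be the
corresponding simple module for the symmetric group. We call a partition
\emph{nested} if all its addable nodes have the same $p$-residue.

\begin{thm}   \label{main3}
 {\rm(i)} Every simple $\overline\F_p\SSS_n$-module is a composition factor of
 the restriction of some $D_\nu$, where $\nu$ is nested and $p$-restricted and
 $n\le|\nu|\le n+p\sqrt{2pn}+p^2$.

 {\rm(ii)} Let $\nu$ be nested and $p$-restricted. Then there are explicit
 partitions $\mu^1,\ldots,\mu^{p-1}$, of total size at most $|\nu|/p$, such that
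 the character of $L(\nu)$ at positive real arguments is the integral of the
 product of the characters of the $L(\mu^j)$ against an explicit positive kernel.
\end{thm}

The precise form of (ii) is given by Theorems \ref{simple} and \ref{integral}.
We deduce it from W.~Turner's description \cite{T} of the decomposition
matrices of RoCK blocks. Because the kernel is positive, inequalities can be
passed through the formula, and so it can be iterated. In \S4 we use this to
enlarge a representation of nearly maximal degree into an infinite sequence of
representations which are almost as good. Theorem \ref{main2} is proved in \S5
by estimating the kernel with logarithmic potential theory.

Throughout, $p$ is fixed, \emph{restricted} means $p$-restricted, $0\in\NN$, and
$C$ denotes a constant depending only on $p$, not always the same one.

\section{A Family of Irreducible Characters}

\subsection{Polynomial representations}
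Let $\Lambda$ be the ring of symmetric functions over $\Q$. We use the notation
$s_\la$, $h_\al$, $e_i$, $f^\perp$ of \cite{M}, but write $P_c$ for the power
sums. The \emph{width} $\wid(f)$ is the degree of $f$ in any one variable.
Let $\vp_\la\in\Lambda$ be the character of $L(\la)$. We call the $\vp_\la$
\emph{simple characters}, and their $\NN$-linear combinations \emph{characters}.

We need the following standard facts, cf.\ \cite{G} and \cite{J}. We have
$s_\la=\sum_\mu d_{\la\mu}\vp_\mu$ with $d_{\la\mu}\in\NN$ and $d_{\la\la}=1$.
If $d_{\la\mu}\neq0$, then $\mu\unlhd\la$ and the two partitions have the same
$p$-core. Products of characters are characters, and $h_c^\perp$ maps characters
to characters. If $\la$ is restricted, then
$\vp_{\la+p\mu}(x)=\vp_\la(x)\vp_\mu(x^p)$ by Steinberg's theorem. For
$\la\vdash n$, the $(1^n)$-weight space $D_\la$ of $L(\la)$ is non-zero exactly
when $\la$ is restricted. These spaces are the simple
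$\overline\F_p\SSS_n$-modules, and $h_1^\perp$ corresponds to restriction to
$\SSS_{n-1}$. So if $\ex_t:\Lambda\to\R$ is the homomorphism with $P_1\mapsto t$
and $P_c\mapsto0$ for $c>1$, then
$$\ex_t(\vp_\la)=\frac{t^n}{n!}\dim D_\la.$$
Note also that $\la_1\le\sqrt{2pn}$ if $\la$ is restricted.

\begin{lem}   \label{weights}
 If $\la\vdash n$ is restricted, then the coefficient of any monomial in
 $\vp_\la$ is at most $\dim D_\la$.
\end{lem}

\begin{proof}
Let $V=\overline\F_p^{\,n}$. As $D_\la\ne0$, the module $L(\la)$ is a quotient
of $V^{\otimes n}$, as a module for the monoid $\operatorname{End}(V)$. The
$\al$-weight space of $V^{\otimes n}$ is the image of the $(1^n)$-weight space
under an endomorphism of $V$ which sends $\al_i$ basis vectors to the $i$th one,
for each $i$. Hence the same is true in $L(\la)$.
\end{proof}

Write $\vp_\la\preceq\vp_\nu$ if $\vp_\la$ is a constituent of
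$h_\al^\perp\vp_\nu$ for some partition $\al$. This relation is transitive. If
$\nu$ is restricted, it implies $\dim D_\la\le\dim D_\nu$ by Lemma \ref{weights}.

\subsection{The abacus}
A partition $\la$ with at most $N$ rows is displayed by $N$ \emph{beads} at the
positions $\la_i+N-i$. For $0\le r\le p-1$, we say that the position $pm+p-1-r$
lies on \emph{runner} $r$ at \emph{level} $m$. Thus the runners are numbered from
right to left. Let $\Delta(x)=\prod_{a<b}(x_a-x_b)$, and let $\Alt$ denote the
alternating sum over all permutations of the variables. Multiplication by
$\Delta(x)$ identifies the symmetric polynomials in $N$ variables with the $N$th
exterior power of the space spanned by the positions, and $s_\la$ with the
exterior product of its beads. An operator described as ``moving a bead'' is
always understood to act on this exterior power as a derivation.

Let $k=(k_1,\ldots,k_{p-1})\in\NN^{p-1}$. We call $N$ \emph{admissible} for $k$ if
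$$N=n_0+\cdots+n_{p-1},\qquad n_r\in\NN,\qquad n_{j-1}-n_j=k_j,$$
that is, if $N\in\sum_jjk_j+p\NN$. We then set $N_j:=n_j+\cdots+n_{p-1}$, so that
$$N_0=N,\qquad N_p=0,\qquad k_j=N_{j-1}-2N_j+N_{j+1}.$$
Let $\rho_k$ be the $p$-core whose beads $b_1>\cdots>b_N$ fill the lowest $n_r$
levels of runner $r$. It has $\sum_jjk_j$ rows and $\sum_j(p-j)k_j$ columns, and
$|\rho_k|$ is a quadratic polynomial in $k$.

For $F\in\Lambda^{\otimes p}$, put
\begin{equation}   \label{iota}
 \iota_k(F)(x_1,\ldots,x_N):=
 \frac{\Alt\bigl(x_1^{b_1}\cdots x_N^{b_N}F(z^0,\ldots,z^{p-1})\bigr)}{\Delta(x)},
\end{equation}
where $z^r$ is the list of the $x_i^p$ with $b_i$ on runner $r$. The image of
$\prod_rs_{\la^{(r)}}(z^r)$ is obtained from $b_1\wedge\cdots\wedge b_N$ by raising
the $i$th highest bead of runner $r$ by $\la^{(r)}_i$ levels. So it is
$\pm s_\la$, where $\la$ has core $\rho_k$ and quotient
$(\la^{(0)},\ldots,\la^{(p-1)})$. In particular, (\ref{iota}) defines a map
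$\iota_k:\Lambda^{\otimes p}\to\Lambda$ which does not depend on $N$.

Let $Y_j$ be the list of all the variables in $z^j,\ldots,z^{p-1}$, each
multiplied by $(-1)^j$. For $g=(g_0,\ldots,g_{p-1})\in\Lambda^p$ we define
$$R_k(g):=\iota_k\bigl(g_0(Y_0)g_1(Y_1)\cdots g_{p-1}(Y_{p-1})\bigr).$$
Clearly $R_k(g)=g_0(x^p)R_k(1,g_1,\ldots,g_{p-1})$. We say that $g$ \emph{fits} $k$
if the $g_j$ are non-zero homogeneous characters and $\wid(g_j)\le k_j$ for all
$j\ge1$. In that case the factors with $j\geq1$ raise no bead to level $n_0$, and so
\begin{equation}   \label{width}
 \begin{aligned}
 \wid R_k(g)&=p\wid(g_0)+\sum_{j\geq1}(p-j)k_j,\\
 \deg R_k(g)&=|\rho_k|+p\sum_{j\geq0}\deg g_j.
 \end{aligned}
\end{equation}

The one deep result that we use is \cite[Theorem 132 and Corollary 134]{T}; see
also \cite{KM}. It says that the decomposition matrix of a RoCK block of a
symmetric group, of any weight, is the Littlewood--Richardson matrix of \cite{CT}
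and \cite{LM} multiplied by a tensor product of decomposition matrices of Schur
algebras. We state the part of it that we need, in the present notation.

\begin{thm}[Turner]   \label{turner}
 Suppose that $k_j\ge w$ for all $j$. Let $\la,\mu$ be partitions with core
 $\rho_k$ and weight $w$ such that $\la^{(0)}=\mu^{(0)}=\emptyset$ (so that they
 are restricted). Then $d_{\la\mu}$ is the coefficient of
 $\prod_{j=1}^{p-1}\vp_{\mu^{(j)}}(X_j)$ in
 \begin{equation}   \label{LR}
  \prod_{r=1}^{p-1}\ \sum_{\al,\beta}c^{\la^{(r)}}_{\al\beta}
  s_\al(X_r)s_{\beta'}(X_{r+1}),
 \end{equation}
 where $X_1,\ldots,X_{p-1}$ are independent sets of variables and $X_p$ is empty.
\end{thm}

The weight of a RoCK block of $\SSS_n$ is $O(\sqrt n)$. The next result applies to
blocks of arbitrary weight. For $p=2$ it also follows, by Ringel duality, from
Donkin's tensor product formula for tilting modules \cite{D}.

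\begin{thm}   \label{simple}
 {\rm(i)} If the $g_j$ are simple characters and $g$ fits $k$, then $R_k(g)$ is a
 simple character. It is restricted if and only if $g_0=1$.

 {\rm(ii)} If $(k',g')$ is a second such pair, with $k_j\le k'_j$ and
 $g_j\preceq g'_j$ for all $j$, then $R_k(g)\preceq R_{k'}(g')$.

 {\rm(iii)} If $\nu$ is nested and restricted, then $\vp_\nu$ is one of the
 characters in {\rm(i)}.
\end{thm}

\begin{proof}
By Steinberg's theorem we may assume in (i) that $g_0=1$. The same goes for
$g_0$ and $g_0'$ in (ii), because
$h^\perp_{\al\cup p\beta}(f\cdot g'_0(x^p))-h_\al^\perp f\cdot(h_\beta^\perp g'_0)(x^p)$
is a character whenever $f$ is.

\medskip
1) First we prove (i) when all $k_j$ are at least $w:=\sum_j\deg g_j$. Consider the
partitions $\la$ with core $\rho_k$ and weight $w$. Those with
$\la^{(0)}=\emptyset$ are the ones with the shortest first row, so they form an
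ideal for the dominance order. Hence their simple characters are the unique
solution of the unitriangular system $s_\la=\sum_\mu d_{\la\mu}\vp_\mu$, with
$\la,\mu$ in this ideal. When $\la$ is built from its core, a bead of runner $r$
passes exactly $r$ beads each time it rises by one level. Therefore
$$s_\la=\iota_k\Bigl(\prod_rs_{\la^{(r)}}((-1)^rz^r)\Bigr).$$
The list $(-1)^rz^r$ is obtained from $Y_r$ by removing the negatives of the
members of $Y_{r+1}$. So the argument of $\iota_k$ is (\ref{LR}) with $X_j=Y_j$.
By Theorem \ref{turner}, the functions
$R_k(1,\vp_{\mu^{(1)}},\ldots,\vp_{\mu^{(p-1)}})$ solve the system, and so they are
the $\vp_\mu$.

\medskip
2) Now let $g$ fit $k$, let $k'$ be obtained by adding $1$ to some $k_j$, and
suppose that $v:=R_{k'}(g)$ is simple and restricted. We show that $R_k(g)$ is
simple and restricted, and that $R_k(g)\preceq v$. Together with 1), this proves (i).

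Take $N$ large and admissible for $k'$. For $1\le r\le p-1$, let $F_r$ move a bead
from runner $r$ to runner $r-1$ within its level, and let $E_r$ do the opposite.
These operators generate an action of $\mathfrak{sl}_p$. They are block components
of multiplication by $h_1$ and of $h_1^\perp$, and their divided powers preserve the
lattice spanned by the $s_\la$. So the divided powers map characters to characters.

Multiplication by $P_c(Y_i)$ corresponds under $\iota_{k'}$, up to sign, to moving a
bead on one of the runners $i,\ldots,p-1$ up by $c$ levels. This commutes with $F_r$
if $i\ne r$. Moreover $F_r$ kills $\iota_{k'}(g_r(Y_r))$, since in each term runner
$r-1$ is full below level $n_{r-1}$, while the beads of runner $r$ lie below level
$n_r+k'_r=n_{r-1}$. Thus the weight vector $v$ is killed by every $F_r$.

It follows that the image of $v$ under any permutation of the runners is obtained,
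up to a sign independent of $g$, by a sequence of steps $u\mapsto E_r^{(c)}u$, where
$F_ru=0$ and $[F_r,E_r]u=cu$. Such a step preserves simplicity, by a familiar
argument (cf.\ \cite{BK}, \cite{CR}). Indeed, each constituent $u'$ of $E_r^{(c)}u$
is killed by $E_r$ and has weight $-c$, whence $F_r^{(c)}u'\ne0$. But
$F_r^{(c)}E_r^{(c)}u=u$ is simple, so $E_r^{(c)}u=u'$. Also $u'\preceq u$. If $u$ is
restricted then so is $u'$, as one sees by applying $\ex_1$ to $h_1^cu'$, which
contains $u$.

Take the cyclic permutation which adds $j$ to the positions on the runners $r\ge j$,
and $j-p$ to the others. Afterwards delete the beads at $0,\ldots,j-1$ and subtract
$j$ from all positions; this does not change the partition displayed. The net effect
is to lower the runners $0,\ldots,j-1$ by one level, removing their lowest beads.
So $\iota_{k'}(F)$ is sent to $\pm\iota_k(F)$, with a sign independent of $F$. Our
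sequence of steps therefore takes $v$ to $\pm R_k(g)$, and the case
$g=(1,\ldots,1)$ shows that the sign is $+$.

\medskip
3) By 2), it is enough to prove (ii) for $k=k'$. Let $\cV$ be the span of the simple
characters $\vp\preceq R_k(g')$. It is stable under all $P_c^\perp$ and under the
projections onto blocks. For $N$ large, let $T_{r,c}$ move a bead of runner $r$ down
by $c$ positions, so that $P_c^\perp=\sum_rT_{r,c}$. If $p\nmid c$, the summands
change the core in different ways, so each of them preserves $\cV$. Since
$$[T_{r+1,pc-1},T_{r,1}]=T_{r,pc}-T_{r+1,pc}\qquad(0\le r\le p-2),$$
each $T_{r,pc}$ preserves $\cV$ as well. Under $\iota_k$, this operator corresponds
to $c\,\partial/\partial P_c(z^r)$. Now the $P_c(Y_j)$ are obtained from the
$P_c(z^r)$ by an invertible linear substitution. Hence $\iota_k^{-1}(\cV)$ is stable
under the $\partial/\partial P_c(Y_j)$, and $\cV$ contains
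$R_k(1,h_{\al^1}^\perp g'_1,\ldots,h_{\al^{p-1}}^\perp g'_{p-1})$ for all partitions
$\al^j$. By (i) this is a character, and for suitable $\al^j$ it has $R_k(g)$ as a
constituent.

\medskip
4) Let $\nu$ be nested and restricted. It has a display $B_0$ in which every bead on
a runner $r\ge1$ has a bead beside it on runner $r-1$. Let $n_r$ be the number of
beads on runner $r$, and $k_j:=n_{j-1}-n_j\geq0$. Suppose that we have defined a
configuration $B_j$ on the runners $j,\ldots,p-1$, with the same property for $r>j$.
Let $\mu^j_i$ be the number of empty levels of $B_j$ below its $i$th highest bead.
After these levels are closed up, runner $j$ has no gaps; let $B_{j+1}$ be what
remains on deleting this runner. As $\nu$ is restricted, $\mu^0=\emptyset$. For
$j\ge1$, $B_j$ occupies $n_j$ of the lowest $n_{j-1}$ levels, so $\mu^j_1\le k_j$.

Up to sign, $\Delta\cdot R_k(1,\vp_{\mu^1},\ldots,\vp_{\mu^{p-1}})$ is built as
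follows. For $j=p-1,\ldots,0$ in turn, take the exterior product with the lowest
$n_j$ positions of runner $j$, and multiply the resulting alternating polynomial by
$\vp_{\mu^j}(x^p)$. On lexicographically leading terms, this step takes $B_{j+1}$ to
$B_j$. So the simple character $R_k(1,\vp_{\mu^1},\ldots,\vp_{\mu^{p-1}})$ is $\vp_\nu$.
\end{proof}

\begin{exmp}
 For $p=3$ we find
 $R_{(1,1)}(1,s_1,s_1)=s_{(3^2,2,1^3)}-s_{(3,2^3,1^2)}-s_{(3,1^8)}$. This gives a
 simple $\SSS_{11}$-module of dimension $990-693-45=252$.
\end{exmp}

The following lemma contains Theorem \ref{main3}(i).

\begin{lem}   \label{sorting}
 Let $\la$ be restricted and $K:=p\lceil\la_1/p\rceil$. Then there is a nested
 restricted partition $\nu$ with $\nu_1\le K$ such that $\vp_\la$ is a constituent
 of $(h_1^\perp)^c\vp_\nu$ for some $c\le pK$.
\end{lem}

\begin{proof}
Use $N$ beads, where $N$ is a large multiple of $p$. If $\la$ is not nested, some bead
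can be moved from a runner $r\ge1$ to runner $r-1$ within its level. This gives a
partition $\la^+$ with one more node and with $\la^+_1\le K$. Since $\vp_\la$ occurs
in $h_1^\perp s_{\la^+}$, it occurs in $h_1^\perp\vp_\mu$ for some constituent
$\vp_\mu$ of $s_{\la^+}$. Then $\mu$ is restricted, $\mu_1\le K$, and $\mu$ has the
same core as $\la^+$. Replace $\la$ by $\mu$ and repeat.

Let $N/p+a_r$ be the number of beads on runner $r$. At every stage $a_r\le K/p$ and
$\sum_ra_r=0$, whence $|\sum_rra_r|\le pK/2$. Each step lowers $\sum_rra_r$ by $1$, so
there are at most $pK$ steps.
\end{proof}

\section{An Integral Formula}

By an \emph{alphabet} we mean a finite list $x=(x_1,\ldots,x_N)$ of positive real
numbers. For $U\ge1$, it is \emph{$U$-bounded} if $N\le e^U$ and $|\log x_a|\le U$ for
all $a$. In this section, $g=(1,g_1,\ldots,g_{p-1})$ fits $k$ and $N$ is admissible
for $k$. For $y=(y^1,\ldots,y^{p-1})$, where $y^j$ is an alphabet of size $N_j$, we put
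$y^0:=x^p$ and
\begin{align*}
 \cE_0(x)&:=\frac12\sum_{a,b}\log\frac{x_a^p-x_b^p}{x_a-x_b},\\
 \cE(x,y)&:=\cE_0(x)+\sum_{j=1}^{p-1}\Bigl(\sum_{a\ne b}\log|y^j_a-y^j_b|
   -\sum_{a,b}\log(y^{j-1}_a+y^j_b)\Bigr).
\end{align*}
The quotients in $\cE_0$ are read as polynomials. We also set $\theta_j:=\pi j/p$.

\begin{thm}   \label{integral}
 For every alphabet $x$ of size $N$,
 $$R_k(g)(x)=c\prod_ax_a^{(p-1)/2}\int e^{\cE(x,y)}
   \prod_{j=1}^{p-1}g_j(y^j)\prod_{j,a}(y^j_a)^{-1/p}\,dy^j_a,$$
 where all variables run over $(0,\infty)$ and
 $$c=p^{-N/2}\prod_{j=1}^{p-1}\frac1{N_j!}\prod_{r=j}^{p-1}
   \Bigl(\frac{\sin\theta_{r-j+1}}\pi\Bigr)^{n_r}.$$
\end{thm}

The kernel is that of the Cauchy matrix chain of random matrix theory, cf.\
\cite{BGS} and \cite{BB}.

\begin{proof}
Let $z_1,\ldots,z_{n+M}>0$ and $-1<\operatorname{Re}\al_i<n$ for $1\le i\le M$. We claim
that, with a sign depending only on $n$ and $M$,
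\begin{multline}   \label{step}
 \det\bigl(1,z_b,\ldots,z_b^{n-1},z_b^{\al_1},\ldots,z_b^{\al_M}\bigr)\\
 =\pm\frac{\Delta(z)}{M!}\prod_{i=1}^M\frac{\sin\pi\al_i}\pi
 \int_{(0,\infty)^M}\frac{\Delta(y)\det(y_a^{\al_i})}{\prod_{a,b}(y_a+z_b)}\,dy.
\end{multline}
For $-1<\al_i<0$ this follows from
$z^\al=-\frac{\sin\pi\al}\pi\int_0^\infty\frac{y^\al\,dy}{y+z}$ and the
Cauchy--Vandermonde determinant
$$\det\Bigl(1,z_b,\ldots,z_b^{n-1},\frac1{y_1+z_b},\ldots,\frac1{y_M+z_b}\Bigr)
  =\pm\frac{\Delta(z)\Delta(y)}{\prod_{a,b}(y_a+z_b)}.$$
The integral in (\ref{step}) converges absolutely in the whole stated range, so the
claim follows by analytic continuation.

For $0\le j\le p-1$, divide $N_j$ positive variables into groups
$(z_{r,m})_{0\le m<n_r}$, $j\le r\le p-1$. Let $z^{\ge i}$ be the union of the groups
with $r\ge i$, and put
$$A_j(z):=\Alt\Bigl(\prod_{r,m}z_{r,m}^{\,m-(r-j)/p}
  \prod_{i>j}g_i\bigl((-1)^{i-j}z^{\ge i}\bigr)\Bigr).$$
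Then $\Delta(x)R_k(g)(x)=\pm\prod_ax_a^{p-1}A_0(x^p)$ and $A_{p-1}=\pm\Delta$. Expand the
product of the $g_i$ into monomials. In each term of $A_j$, the variables of group $j$
have the exponents $0,\ldots,n_j-1$. A variable of a group $r>j$ has an exponent
$\al=m'-(r-j)/p$, where $m'$ is an integer with
$$0\le m'\le n_r-1+k_{j+1}+\cdots+k_r=n_j-1.$$
So (\ref{step}) applies, with $n=n_j$ and $M=N_{j+1}$. Here
$\sin\pi\al=-(-1)^{m'}\sin\theta_{r-j}$, and up to a fixed sign the factors $(-1)^{m'}$
have the effect of negating the arguments of the $g_i$. Hence
\begin{multline*}
 A_j(z)=\pm\frac{\Delta(z)}{N_{j+1}!}\prod_{r>j}
  \Bigl(\frac{\sin\theta_{r-j}}\pi\Bigr)^{n_r}\\
  \times\int\frac{\Delta(y)\,g_{j+1}(y)A_{j+1}(y)}{\prod_{a,b}(y_a+z_b)}
  \prod_ay_a^{-1/p}\,dy_a.
\end{multline*}
Combining these identities, we obtain an iterated integral with a non-negative
integrand. This is the asserted formula, up to a sign independent of $g$ and $x$. The
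sign is $+$, since $R_k(1,\ldots,1)=s_{\rho_k}$ is positive at $x$. Alphabets with
repeated entries are covered by continuity.
\end{proof}

Next we show that the integral is controlled by a single point, which is not too far out.

\begin{lem}   \label{point}
 Let $x$ be $U$-bounded and $R_k(g)(x)\ne0$. Then there are $CU$-bounded alphabets
 $y^j$, each with distinct entries, such that
 $$\log R_k(g)(x)\le\cE(x,y)+\sum_{j=1}^{p-1}\log g_j(y^j)+CNU.$$
\end{lem}

\begin{proof}
1) Put $\delta:=p^{-4}$, $u^j_a:=\log y^j_a$ and
$$\Theta:=\cE(x,y)+\sum_j\log g_j(y^j)
  +\sum_{j,a}\Bigl(\bigl(1-\tfrac1p\bigr)u^j_a+\delta\log\cosh u^j_a\Bigr).$$
As $(\cosh u)^{-\delta}$ is integrable, Theorem \ref{integral} gives
$\log R_k(g)(x)\le\sup\Theta+CNU$. So it suffices to show that $\Theta$ attains its
supremum at a point with all $|u^j_a|\le CU$.

For $c\in\NN^{p-1}$, put $c_0=c_p=0$, $|c|:=\sum_jc_j$ and
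$q(c):=\frac12\sum_{j=1}^p(c_j-c_{j-1})^2$. Since
$\sum_j|c_j-c_{j-1}|\ge2|c|/(p-1)$, we have $q(c)\ge|c|/(p-1)$ by integrality and
$q(c)\ge2|c|^2/p^3$ by the Cauchy--Schwarz inequality. Consequently
\begin{equation}   \label{coercive}
 q(c)-\bigl(\tfrac1p+\delta\bigr)|c|\ge\delta|c|^2.
\end{equation}
Let $c_j(s)$ and $\bar c_j(s)$ be the numbers of entries of $y^j$ which are $\ge s$ and
$\le s$, respectively. We use $|v-w|\le\max(v,w)\le v+w$, and the fact that $g_j(y^j)$
is at most a constant times $\prod_a\max(1,y^j_a)^{k_j}$. Since
$k_j=N_{j-1}-2N_j+N_{j+1}$, we find that $\Theta$ is at most a constant (depending on
$x$ and $g$) minus
$$\int_1^\infty q(c(s))\frac{ds}s
 +\int_0^1\Bigl(q(\bar c(s))-\bigl(\tfrac1p+\delta\bigr)|\bar c(s)|\Bigr)\frac{ds}s.$$
By (\ref{coercive}) this expression is at least $\delta\sum|u^j_a|$. So $\Theta$ has a
maximum. There the entries of each $y^j$ are distinct, and all
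$\partial\Theta/\partial u^j_a$ vanish.

\medskip
2) Let $\eta:=\delta/2$. For $v>w>0$ and $z>0$ we have
\begin{gather*}
 \frac{v^{1+\eta}-w^{1+\eta}}{v-w}\le v^\eta+\eta w^\eta,\qquad
 \frac{v^{1+\eta}+w^{1+\eta}}{v+w}\ge v^\eta-\eta w^\eta,\\
 \frac{v^{1+\eta}}{v+z}\ge v^\eta-z^\eta,
\end{gather*}
and also $0\le\partial\log g_j/\partial u^j_a\le k_j$. Inserting these bounds, the
third one for the entries $z$ of $y^0$, we get
$$0=\sum_{j,a}(y^j_a)^\eta\frac{\partial\Theta}{\partial u^j_a}
 \le N^2e^{\eta pU}-\int_0^\infty\bigl(q(c(s))-\eta|c(s)|^2\bigr)\,\eta s^{\eta-1}ds.$$
By (\ref{coercive}) the integral is at least $\eta\max_{j,a}(y^j_a)^\eta$. Hence
$u^j_a\le CU$. In the same way, the inequalities
\begin{gather*}
 \frac{v^{1-\eta}-w^{1-\eta}}{v-w}\ge(1-\eta)v^{-\eta},\qquad
 \frac{v^{1-\eta}+w^{1-\eta}}{v+w}\le(1+\eta)v^{-\eta},\\
 \frac{v^{1-\eta}}{v+z}\le z^{-\eta}
\end{gather*}
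show that $0=-\sum(y^j_a)^{-\eta}\,\partial\Theta/\partial u^j_a$ is at most
$$N^2e^{\eta pU}-\int_0^\infty\Bigl(q(\bar c(s))-\bigl(\tfrac1p+\delta\bigr)|\bar c(s)|
  -\eta|\bar c(s)|^2\Bigr)\eta s^{-\eta-1}ds.$$
This integral is at least $\eta\max_{j,a}(y^j_a)^{-\eta}$, whence $u^j_a\ge-CU$.
\end{proof}

From now on we place the entries of $y^j$ on the half-line $I_j:=(-1)^j\R_{>0}$, and a
measure with index $j$ will always live on $I_j$. Put
$[\mu,\nu]:=\iint\log|z-w|\,d\mu(z)d\nu(w)$. For measures
$\mu=(\mu_1,\ldots,\mu_{p-1})$ we set $\mu_0:=\sum_a\delta_{x_a^p}$ and
$$\cE(x,\mu):=\cE_0(x)+\sum_{j=1}^{p-1}\bigl([\mu_j,\mu_j]-[\mu_{j-1},\mu_j]\bigr).$$
For counting measures, with the diagonal omitted, this is $\cE(x,y)$.

For a number $x>0$ and $1\le j\le p-1$, let $\beta^x_j$ be the image under
$\xi\mapsto(-1)^j\xi^p$ of the measure
\begin{equation}   \label{beta}
 \frac{\sin\theta_j}\pi\cdot\frac{x\,d\xi}{|\xi-xe^{i\theta_j}|^2}\qquad(\xi>0).
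\end{equation}
Put $\beta^x_0:=\delta_{x^p}$ and $\beta^x_p:=0$. Then $\beta_j^x$ has mass $(p-j)/p$. For
an alphabet $x$, we set $\beta^x_j:=\sum_a\beta_j^{x_a}$.

\begin{lem}   \label{potential}
 Let $x,x'$ be positive numbers and $1\le j\le p-1$. Then:
 \begin{enumerate}
  \item[\rm(i)] $[2\beta^x_j-\beta^x_{j-1}-\beta^x_{j+1},\delta_z]=0$ for all $z\in I_j$;
  \item[\rm(ii)] $[\beta^{x'}_0,\beta^x_1]=\log\bigl((x^p-x'^p)/(x-x')\bigr)$;
  \item[\rm(iii)] $[\beta^x_j,\delta_0]=(p-j)\log x$.
 \end{enumerate}
\end{lem}

\begin{proof}
We claim that, for $|\arg\zeta|\le\pi/p$,
$$V_j(\zeta):=\int\log(\zeta^p+|w|)\,d\beta^x_j(w)=\sum_s\log(\zeta+xe^{i\pi s/p}),$$
where $s$ runs over the $p-j$ integers $p-j-1,\ p-j-3,\ldots,-(p-j-1)$. Both sides are
holomorphic inside the sector and have bounded imaginary part. At
$\zeta=\xi e^{\pm i\pi/p}$, both imaginary parts equal
$\pm(\pi-\theta_j+\arg(\xi-xe^{i\theta_j}))$. So the difference is constant, and it tends
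to $0$ as $\zeta\to+\infty$. This proves the claim, which for real $\zeta$ also holds
when $j=0$ or $p$. It gives
$2\operatorname{Re}V_j(\xi e^{i\pi/p})=V_{j-1}(\xi)+V_{j+1}(\xi)$, which is (i). The
values $V_1(x')$ and $V_j(0)$ give (ii) and (iii).
\end{proof}

This allows us to compare the values of $R_k(g)$ at alphabets of different sizes.

\begin{prop}   \label{compare}
 Let $x$ and $x'$ be $U$-bounded alphabets of admissible sizes $N\geq1$ and $N'\ge2N$.
 If $\beta^{x'}_j\ge\beta^x_j$ for $1\le j\le p-1$, then
 $$R_k(g)(x)\le e^{CN'U}R_k(g)(x').$$
\end{prop}

\begin{proof}
Put $\beta_j:=\beta_j^{x'}-\beta_j^x$. For $1\le j\le p-1$ this is a positive measure of
mass $M_j=N'_j-N_j\ge N'/2p$. Let $w^j$ consist of $M_j$ independent random points with
law $\beta_j/M_j$. By (\ref{beta}), the logarithm of the absolute value of such a point
has density at most $C$ and first absolute moment at most $CU$.

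Fix $y$, with counting measures $\mu_j$. By Lemma \ref{potential}(ii),
$$\cE_0(x')-\cE_0(x)=[\mu_0,\beta_1]+\tfrac12[\beta_0,\beta_1].$$
Using this, we find that the expected value of $\cE(x',y\cup w)-\cE(x,y)$ is
$$\sum_{j=1}^{p-1}\Bigl(\bigl[\mu_j+\tfrac12\beta_j,\,2\beta_j-\beta_{j-1}-\beta_{j+1}\bigr]
  -\frac{[\beta_j,\beta_j]}{M_j}\Bigr).$$
The first terms vanish by Lemma \ref{potential}(i), and $[\beta_j,\beta_j]\le CM_j^2U$.
Jensen's inequality and the bound on the densities now give
$$\int e^{\cE(x',y\cup w)}\prod_{j,a}(w^j_a)^{-1/p}\,dw^j_a\ge e^{\cE(x,y)-CN'U}.$$
Since $g_j(y^j\cup w^j)\ge g_j(y^j)$, the result follows from Theorem \ref{integral} on
integrating over $y$.
\end{proof}

\section{The Existence of the Growth Rate}

\subsection{Towers}
A \emph{tower} $\tau$ of depth $0$ is a partition $\la$, and we put
$\vp_\tau:=\vp_\la$ and $s_\tau:=s_\la$. A tower of depth $d\ge1$ is a tuple
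$\tau=(k;\tau_0,\ldots,\tau_{p-1})$, where $k\in p^d\NN^{p-1}$, the $\tau_j$ are towers of
depth $d-1$, and $(\vp_{\tau_0},\ldots,\vp_{\tau_{p-1}})$ fits $k$. We put
$$\vp_\tau:=R_k(\vp_{\tau_0},\ldots,\vp_{\tau_{p-1}}),\qquad
  s_\tau:=R_k(s_{\tau_0},\ldots,s_{\tau_{p-1}}),$$
and $|\tau|:=\deg\vp_\tau$. The $p^d$ partitions from which $\tau$ is built are its
\emph{leaves}. By Theorem \ref{simple} and (\ref{width}), $\vp_\tau$ is a simple character,
and $s_\tau$ is a character of the same width which contains it.

Suppose that $d\geq1$ and that $x$ is an alphabet whose size $N$ is divisible by $p^d$. If
$\rho_k$ has more than $N$ rows, then $\vp_\tau(x)=s_\tau(x)=0$. Otherwise $N$ is admissible
and all $N_j$ are divisible by $p^{d-1}$. So Theorem \ref{integral} can be applied at every
stage of the tower. For a partition $\la$ with at most $N$ rows and for decreasing $x$, we have
\begin{equation}   \label{leaf}
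 x^\la\le\vp_\la(x)\le s_\la(x)\le(N+1)^{|\la|}x^\la,
\end{equation}
where $x^\la=\prod_ax_a^{\la_a}$. Since $\sum_j|\tau_j|\le|\tau|/p$, induction gives
\begin{equation}   \label{majorant}
 s_\tau(x)\le(N+1)^{|\tau|/p^d}\vp_\tau(x).
\end{equation}
Thus it does not matter much that the characters of the leaves are unknown.

\begin{prop}   \label{tower}
 There is a constant $B=B(p)$ with the following property. If $\vp$ is a simple character
 of degree at most $n$, where $n\ge1$, and $d\ge0$, then there is a tower $\tau$ of depth
 $d$ with
 $$\vp\preceq\vp_\tau,\qquad\wid(\vp_\tau)\le\wid(\vp)+B^d,\qquad
   |\tau|\le\deg\vp+B^{2d}\sqrt n.$$
 If $\vp$ is restricted, then $\vp_\tau$ can be chosen restricted.
\end{prop}

\begin{proof}
For $\vp=1$ we always take the tower with $|\tau|=0$. The case $d=0$ is trivial, so let
$d\geq1$. Apply Lemma \ref{sorting} and Theorem \ref{simple}(iii) to the restricted
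Steinberg factor of $\vp$. We get $\vp\preceq R_k(g)$, where the $g_j$ are simple, $g$ fits
$k$, and $g_0=1$ if $\vp$ is restricted. The width has grown by less than $p$ and the degree
by at most $C\sqrt n$. Also $k_j\le C\sqrt n$ and $\deg g_j\le Cn$.

Choose towers $\tau_j$ of depth $d-1$ for the $g_j$ by induction, and let $k'_j$ be the least
multiple of $p^d$ which is at least $k_j+B^{d-1}$. Then $\tau:=(k';\tau_0,\ldots,\tau_{p-1})$
is a tower, and $\vp\preceq\vp_\tau$ by Theorem \ref{simple}(ii). If $B\ge p$, then
$k'_j-k_j\le(p+1)B^{d-1}$. By (\ref{width}), the total increases in width and degree are at
most $CB^{d-1}$ and $CB^{2d-2}\sqrt n$, with $C$ independent of $B$. It remains to take
$B\ge C$.
\end{proof}

For an integer $m\ge1$, let $m\tau$ be obtained from $\tau$ by multiplying all the vectors
$k$ by $m$, and replacing each node of each leaf by an $m\times m$ square. By (\ref{width})
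all widths are multiplied by $m$, so $m\tau$ is again a tower. Its size $|m\tau|$ is a
polynomial in $m$ of degree at most $2$. If $d\ge1$ and $\vp_\tau$ is restricted, then
$|\tau_0|=0$, so $\vp_{m\tau}$ is restricted too. Let $x^{(m)}$ be the alphabet $x$ with each
entry repeated $m$ times.

\begin{prop}   \label{dilate}
 There is a constant $B'=B'(p)$ such that, for any tower $\tau$ of depth $d$ and any
 $U$-bounded alphabet $x$ of size $N$ with $p^d\mid N$ and $\vp_\tau(x)\neq0$,
 $$\liminf_{m\to\infty}\frac{\log\vp_{m\tau}(x^{(m)})}{m^2}
  \ge\log\vp_\tau(x)-(B')^dNU-\frac{|\tau|}{p^d}\log(N+1).$$
\end{prop}

\begin{proof}
For $d=0$ this follows from (\ref{leaf}), since the highest weight alone contributes
$(x^\la)^{m^2}$ to $\vp_{m\tau}(x^{(m)})$. The case $N=0$ is trivial. Let $d,N\ge1$. By Lemma
\ref{point}, there are strictly increasing $CU$-bounded alphabets $y^1,\ldots,y^{p-1}$ with
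$$\log\vp_\tau(x)\le\cE(x,y)+\sum_{j=0}^{p-1}\log\vp_{\tau_j}(y^j)+CNU.$$
In the integral for $\vp_{m\tau}(x^{(m)})$, restrict the variables $\tilde y^j_i$,
$1\le i\le mN_j$, to the box
$$\frac{i-1/2}{mN^2}\le\log\frac{\tilde y^j_i}{y^j_{\lceil i/m\rceil}}\le\frac i{mN^2}.$$
Each entry of $y^j$ is thus replaced by a cluster of $m$ larger numbers, whence
$\vp_{m\tau_j}(\tilde y^j)\ge\vp_{m\tau_j}((y^j)^{(m)})$. Points in the clusters of $y^j_a$ and
$y^j_b$ are at least $|y^j_a-y^j_b|$ apart. Two points $\tilde y^j_i,\tilde y^j_{i'}$ in the
cluster of $y^j_a$ are at least $y^j_a|i-i'|/2mN^2$ apart, so each cluster contributes at least
$-Cm^2U$ to $\cE$. The sums $y^{j-1}_a+y^j_b$ grow by a factor of at most $e^{1/N}$. Hence, on
the box,
$$\cE(x^{(m)},\tilde y)\ge m^2\bigl(\cE(x,y)-CNU\bigr).$$
The volume of the box and the other factors in Theorem \ref{integral} are $e^{O(m\log m)}$ as
$m\to\infty$. So $\log\vp_{m\tau}(x^{(m)})$ is at least
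$$m^2\bigl(\cE(x,y)-CNU\bigr)+\sum_{j=0}^{p-1}\log\vp_{m\tau_j}\bigl((y^j)^{(m)}\bigr)-o(m^2).$$
Now apply the induction hypothesis to the pairs $(\tau_j,y^j)$, and use
$\sum_j|\tau_j|\le|\tau|/p$.
\end{proof}

\subsection{Degrees and character values}
Put
$$\gam(n):=\Bigl(\frac{b_p(\SSS_n)^2}{n!}\Bigr)^{1/n}\le1,\qquad
  W(t):=\max_\la\ \ex_t(\vp_\la)\geq1,$$
where $\la$ runs over all partitions. Then
\begin{equation}   \label{W}
 W(t)^2=\max_n\frac{(\gam(n)t^2)^n}{n!}.
\end{equation}
The next two propositions allow us to pass from $\ex_t$ to a finite alphabet and back.

\begin{prop}   \label{down}
 For large $t$, let $d$ be the least integer with $p^d\ge\log^2t$. There are a tower $\tau$ of
 depth $d$, with $\vp_\tau$ restricted and $|\tau|=O(t^2)$, and a $(2\log t)$-bounded alphabet
 $x$ of size $N\le t^{7/4}$, with $p^d\mid N$, such that as $t\to\infty$:
 \begin{enumerate}
  \item[\rm(i)] $\log\vp_\tau(x)\ge\log W(t)-o(t^2)$;
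  \item[\rm(ii)] $\max_ax_a\to0$ and $\sum_ax_a=t+o(t)$;
  \item[\rm(iii)] $\sum_ax_a\xi^2/|\xi-x_ae^{i\theta_j}|^2\le t+o(t)$, uniformly for $\xi>0$
   and $1\le j\le p-1$.
 \end{enumerate}
\end{prop}

\begin{proof}
1) Choose $\la$ with $\ex_t(\vp_\la)=W(t)$. It is restricted, and $|\la|\le et^2$ because
$W(t)\ge1$. Let $h$ be its number of rows, and let $\bar\la$ be obtained by removing the first
column. Then $\vp_\la$ is a constituent of $e_h\vp_{\bar\la}$. So $W(t)\le W(t)t^h/h!$, and
$h\le et$.

Take a tower $\tau$ for $\vp_\la$ from Proposition \ref{tower}. Any constant to the power $d$
is $t^{o(1)}$, so $c:=|\tau|-|\la|\le t^{1+o(1)}$. By Lemma \ref{weights},
\begin{equation}   \label{lose}
 \ex_t(s_\tau)\ge\ex_t(\vp_\tau)\ge W(t)\frac{t^c\,|\la|!}{|\tau|!}\ge W(t)e^{-o(t^2)}.
\end{equation}

\medskip
2) Since $\vp_\la\preceq\vp_\tau$, the character $\vp_\tau$ is non-zero in $h+c$ variables. By
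Theorem \ref{integral} and induction, all leaves of $\tau$ and all cores $\rho_k$ occurring in
$\tau$ have at most $h+c+p^d$ rows. Let $\hgt(f)$ be the largest number of rows of a partition
$\mu$ such that $s_\mu$ has non-zero coefficient in $f$. By the Littlewood--Richardson rule,
$\prod_jg_j(Y_j)$ only involves quotients whose components have at most $\sum_j\hgt(g_j)$ rows.
Therefore
$$\hgt R_k(g)\le\hgt(s_{\rho_k})+p\sum_j\hgt(g_j).$$
It follows that $\hgt(s_\tau)\le t^{1+o(1)}$. Also $\wid(s_\tau)=O(t)$, as $\vp_\tau$ is
restricted. By the dual Jacobi--Trudi formula, $s_\tau$ is a polynomial in $e_1,\ldots,e_H$ for
some $H$ with $t\le H\le t^{1+o(1)}$.

\medskip
3) Let $M:=\lceil t^{3/2}\rceil$ and $J:=\lfloor\frac15\log_2t\rfloor$. Let the alphabet $x'$
contain, for each $1\le i\le J$, exactly $2^iM$ entries equal to $t/(2^iMJ)$. Then
$\sum x'_a=t$ and $\max x'_a\le t^{-1/2}$. For $|z|\le t^{1/4}$, the function
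$$G(z):=e^{tz}\prod_a(1+x'_az)^{-1}$$
satisfies $|\log G(z)|\le\sum_a|x'_az|^2\le t$. Let $G_H$ be its Taylor polynomial of degree $H$.
For $|z|\le e^{-3}t^{1/4}$, Cauchy's estimate gives $|G-G_H|<e^{t-3H}<|G|$. Hence
$$G_H(z)=\prod_{a=1}^H(1+x''_az)$$
with complex numbers $x''_a$ of modulus at most $e^3t^{-1/4}$. By construction
$e_i(x',x'')=t^i/i!=\ex_t(e_i)$ for $i\le H$, and so $\ex_t(s_\tau)=s_\tau(x',x'')$.

Let $x$ consist of $x'$ and between $H$ and $H+p^d$ entries equal to $e^3t^{-1/4}$, their number
being chosen so that $p^d\mid N$. As $s_\tau$ has non-negative coefficients,
$\ex_t(s_\tau)\le s_\tau(x)$. So (i) follows from (\ref{majorant}) and (\ref{lose}). The added
entries have sum $o(t)$, which gives (ii). For (iii), note that
$|1-se^{i\theta_j}|^{-2}\le1+C\min(s,1/s)$ for $s>0$. The $J$ distinct values of $x'_a/\xi$ form a
geometric progression, so $x'$ contributes at most $t(1+C/J)$. The added entries contribute $o(t)$.
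\end{proof}

\begin{prop}   \label{up}
 Fix $T>0$ and a tower $\tau$ of positive depth with $\vp_\tau$ restricted. Let $x'$ consist of
 $M$ entries equal to $Tm/M$, where $M\sim m^2/\log^2m$. Then, as $m\to\infty$,
 $$\vp_{m\tau}(x')\le1+e^{o(m^2)}\ex_{Tm}(\vp_{m\tau}).$$
\end{prop}

\begin{proof}
Implied constants may depend on $\tau$ and $T$. For $f\in\Lambda$ of degree $n$ write
$$f=\sum_\al f_\al P_\al=\frac1{n!}\sum_{\sigma\in\SSS_n}\langle f,P_\sigma\rangle P_\sigma,$$
where $P_\sigma$ is the product of power sums given by the cycle type of $\sigma$. By Newton's
identities, $P_c$ is a combination of the $h_\al$ whose coefficients have absolute sum at most
$2^c-1\le3^{c-1}$. So if $\sigma$ has $n-r$ cycles, then
\begin{equation}   \label{newton}
 |\langle f,P_\sigma\rangle|\le3^r\max_\al|\langle f,h_\al\rangle|,
\end{equation}
and the $\langle f,h_\al\rangle$ are the monomial coefficients of $f$.

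\medskip
1) Put $\|f\|:=\sum_\al|f_\al|m^{\ell(\al)}$, and use the analogous norm on
$\Lambda^{\otimes p}$. It is submultiplicative and unchanged by $f\mapsto f(x^p)$. We show by
induction on the depth that $\|\vp_{m\tau}\|\le e^{O(m^2)}$ for every tower $\tau$.

In depth $0$, the partition $m\tau$ has $O(m)$ rows and columns, and boundedly many distinct
parts. So its Steinberg factorization has $O(\log m)$ factors, each a twist of a simple character
of degree $O(m)$. By (\ref{newton}) each factor has norm $e^{O(m\log m)}$, which suffices.

For the induction step, let $\|\cdot\|_2$ be the norm for which the Schur functions are
orthonormal. In degree $n$ we have $\|P_\al\|_2^2\le n^{\ell(\al)}$ and
$$\sum_\al\frac{m^{2\ell(\al)}}{\|P_\al\|_2^2}=\binom{m^2+n-1}n.$$
So the two norms agree up to a factor $e^{O(m^2)}$ when $n=O(m^2)$, and likewise on
$\Lambda^{\otimes p}$. It remains to note that $\|g_j(Y_j)\|\le p^{\deg g_j}\|g_j\|$ and that
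$\iota_k$ preserves $\|\cdot\|_2$.

\medskip
2) Now let $f=\vp_{m\tau}$, $n=|m\tau|=O(m^2)$ and $t=Tm$. If $\sigma$ has $n-r$ cycles, then
$$P_\sigma(x')=t^nM^{-r}=t^{n-r}(t/M)^r.$$
For large $m$ we have $t/M\le m^{-1/2}$. So by 1), if $K$ is a large enough constant, the terms
with $r>r_0:=Km^2/\log m$ contribute at most $1$ to $f(x')$. At most $(n^2/2)^r/r!$ permutations
have $n-r$ cycles. By (\ref{newton}) and Lemma \ref{weights}, the remaining terms contribute at
most $\ex_t(f)$ times
$$\sum_{r\le r_0}\frac1{r!}\Bigl(\frac{3n^2}{2M}\Bigr)^r
 \le(\log m)^{3r_0}\exp\Bigl(\frac{3n^2}{2M\log^3m}\Bigr)=e^{o(m^2)}.$$
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put
\begin{equation}   \label{omega}
 \omega:=\limsup_{t\to\infty}\frac{2\log W(t)}{t^2}\ge0.
\end{equation}
Taking $t^2=n/\gam(n)$ in (\ref{W}) shows that $\limsup\gam(n)\le\omega$. We prove that
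$\liminf\gam(n)\ge\omega$, and for this we may assume $\omega>0$.

Let $t$ be large, and take $\tau$ and $x$ from Proposition \ref{down}. By Proposition
\ref{dilate},
$$v:=\liminf_{m\to\infty}\frac{\log\vp_{m\tau}(x^{(m)})}{m^2}\ge\log W(t)-o(t^2).$$
Let $T_0=t+o(t)$ be the bound in Proposition \ref{down}(iii), and $T:=T_0+1$. Assume that $v>0$,
keep $t$ fixed, and let $m\to\infty$. Let $x'$ be as in Proposition \ref{up}, with $p\mid M$.
Apart from the common factor $m\sin\theta_j/\pi$, the density (\ref{beta}) of $\beta_j^{x'}$ is at
least $T/(\xi+Tm/M)^2$. That of $\beta_j^{x^{(m)}}$ is at most $T_0/\xi^2$, and is also bounded
independently of $\xi$ and $m$. As $Tm/M\to0$, Proposition \ref{compare} applies to $x^{(m)}$ and
$x'$ for large $m$, with $U=O(\log m)$. Since $M\log m=o(m^2)$, this and Proposition \ref{up} give
$$\ex_{Tm}(\vp_{m\tau})\ge e^{vm^2-o(m^2)}.$$
In particular $n_m:=|m\tau|\to\infty$. The square of the left side is at most
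$(\gam(n_m)T^2m^2)^{n_m}/n_m!\le\exp(\gam(n_m)T^2m^2)$. Hence $\liminf_m\gam(n_m)\ge2v/T^2$.

Now $n_{m+1}-n_m=O(\sqrt{n_m})$, and $b_p(\SSS_n)$ is non-decreasing in $n$. Therefore
$\liminf_n\gam(n)\ge2v/T^2$. Letting $t\to\infty$ along a sequence which realizes (\ref{omega}),
we conclude that $\gam(n)\to\omega$. The statement for $\AAA_n$ follows, since
$b_p(\SSS_n)/2\le b_p(\AAA_n)\le b_p(\SSS_n)$ by Clifford's theorem.
\end{proof}

\section{Bounds for the Growth Rate}

We have seen that $\gam_p$ is the number $\omega$ in (\ref{omega}). To estimate it, we separate
from $\cE$ a part whose maximum can be computed exactly. In this section $x$ is an alphabet of
size $N$, depending on $t$, with
\begin{equation}   \label{small}
 \max_ax_a\to0,\qquad\sum_ax_a=t+o(t)\qquad(t\to\infty).
\end{equation}

For real $z$, put $\hat z:=z$ if $|z|\le1$ and $\hat z:=1/z$ otherwise. Let
$$\Gamma(z,w):=\log|z-w|-\log^+|z|-\log^+|w|-\log(1-\hat z\hat w),$$
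and extend $\Gamma$ bilinearly to measures. For $\mu=(\mu_1,\ldots,\mu_{p-1})$, with $\mu_0$ as
before, define $Q_c(\mu_j):=\int|\hat z|^c\,d\mu_j$ and
$$\cS(\mu):=\cE_0(x)+\sum_{j=1}^{p-1}\bigl(\Gamma(\mu_j,\mu_j)-\Gamma(\mu_{j-1},\mu_j)\bigr).$$
If the $\mu_j$ have finite logarithmic energy and masses $N_j$, and
$k_j=N_{j-1}-2N_j+N_{j+1}$, then the definitions give
\begin{multline}   \label{split}
 \cE(x,\mu)+\sum_{j=1}^{p-1}k_j\int\log^+|z|\,d\mu_j\\
 =\cS(\mu)-\sum_{j=1}^{p-1}\Bigl(\sum_{c\ge1}\frac{Q_c(\mu_j)^2}c
 +\iint\log(1+|\hat z\hat w|)\,d\mu_{j-1}\,d\mu_j\Bigr).
\end{multline}
Let $\mu^*_j$ be the restriction of $\beta_j^x-\beta_j^{1/x}$ to $(-1,1)$. By (\ref{beta}) this is
a positive measure. In the variable $\xi\in(0,1)$, its density divided by $t$ is at most
$C\xi^{-2}$, and tends to $(\xi^{-2}-1)\sin\theta_j/\pi$. Hence for $1\le j\le p-1$,
\begin{equation}   \label{moments}
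 \frac{Q_c(\mu^*_j)}t\le\frac Cc,\qquad
 \frac{Q_c(\mu^*_j)}t\to\frac{2\sin\theta_j}{\pi(p^2c^2-1)}.
\end{equation}

\begin{lem}   \label{green}
 We have $\cS(\mu^*)=t^2/2+o(t^2)$. For positive measures $\mu_j$ of finite logarithmic energy we
 have, uniformly in $\mu$,
 $$\cS(\mu)-\frac12\sum_{j=1}^{p-1}Q_1(\mu_j)^2
  \le\frac{t^2}2\Bigl(1-\frac{256}{351\pi^2p^3}\Bigr)+o(t^2).$$
\end{lem}

\begin{proof}
The map $z\mapsto1/z$ interchanges $\beta_j^x$ and $\beta_j^{1/x}$. So for $|z|<1$,
$$[\beta^x_j-\beta_j^{1/x},\delta_z]=\Gamma(\mu^*_j,\delta_z)+\int\log|w|\,d\mu^*_j(w).$$
Setting $z=0$ and using Lemma \ref{potential}(iii), we see that the last integral is
$(p-j)\sum_a\log x_a$. This is also true for $\mu_0^*=\mu_0$ and $\mu^*_p=0$. Since
$\Gamma(z,w)=0$ for $|w|<1\le|z|$, Lemma \ref{potential}(i) and (ii) now yield
\begin{gather*}
 \Gamma(2\mu^*_j-\mu^*_{j-1}-\mu^*_{j+1},\delta_z)=0\qquad(z\in I_j),\\
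 \cS(\mu^*)=\cE_0(x)-\frac12\Gamma(\mu_0,\mu^*_1)
 =\frac12\sum_{a,b}\log\frac{1-(x_ax_b)^p}{1-x_ax_b}.
\end{gather*}
The first assertion follows from (\ref{small}). Put $\nu_j:=\mu_j-\mu^*_j$, with $\nu_0=\nu_p=0$.
Then
$$\cS(\mu)=\cS(\mu^*)+\frac12\sum_{r=0}^{p-1}\Gamma(\nu_r-\nu_{r+1},\nu_r-\nu_{r+1}).$$

The kernel $-\Gamma$ is the Green function of the complement of the unit circle in the Riemann
sphere. So for a signed measure $\sigma$, the Dirichlet integral of its Green potential is
$-2\pi\Gamma(\sigma,\sigma)$. The function $\psi(z):=\max(1-|z|^2,0)\operatorname{Re}z$ vanishes on
the circle and has Dirichlet integral $2\pi/3$. By Green's formula and the Cauchy--Schwarz
inequality,
$$-\Gamma(\sigma,\sigma)\ge3\Bigl(\int\psi\,d\sigma\Bigr)^2.$$
Let $u_j:=\int|\psi|\,d\mu_j\le Q_1(\mu_j)$ for $1\le j\le p-1$, let $u_0=u_p=0$, and put
$v_r:=u_r+u_{r+1}$. Define $u^*_j$ and $v^*_r$ from $\mu^*$ in the same way. Since $\psi$ is odd,
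$\int\psi\,d(\nu_r-\nu_{r+1})=\pm(v_r-v^*_r)$. Also $\sum v_r^2\le4\sum u_j^2$. Therefore
\begin{align*}
 \cS(\mu^*)-\cS(\mu)+\frac12\sum_jQ_1(\mu_j)^2
 &\ge\sum_r\Bigl(\frac32(v_r-v^*_r)^2+\frac18v_r^2\Bigr)\\
 &\ge\frac3{26}\sum_r(v^*_r)^2\ge\frac3{13}\sum_j(u^*_j)^2.
\end{align*}
By (\ref{moments}), $u^*_j=Q_1(\mu^*_j)-Q_3(\mu^*_j)\ge16t\sin\theta_j/(9\pi p^2)-o(t)$. As
$\sum_j\sin^2\theta_j=p/2$, the lemma follows.
\end{proof}

\begin{lem}   \label{schur}
 Let $y$ be an alphabet of size $M$, let $\la_1\le K$, and let $0<\kappa<1$. Then
 $$\vp_\la(y)\le\kappa^{-KM}(1-\kappa)^{-M}\prod_a\max(1,y_a)^K
  \prod_{a,b}(1-\kappa^2\hat y_a\hat y_b)^{-1/2}.$$
\end{lem}

\begin{proof}
By \cite[I.5, Example 16]{M},
$$\vp_\la(y)\le Z(y):=\sum_{\nu_1\le K}s_\nu(y)
 =\frac{\det(y_a^{b-1}-y_a^{K+2M-b})}{\det(y_a^{b-1}-y_a^{2M-b})}.$$
Replacing $y_a$ by $1/y_a$ multiplies the right side by $y_a^{-K}$, so
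$Z(y)=Z(\hat y)\prod_a\max(1,y_a)^K$. As $Z$ has degree at most $KM$, we have
$Z(\hat y)\le\kappa^{-KM}\sum_\nu s_\nu(\kappa\hat y)$. Now use the identity
$\sum_\nu s_\nu(w)=\prod_a(1-w_a)^{-1}\prod_{a<b}(1-w_aw_b)^{-1}$ of \cite[I.5, Example 4]{M}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
1) First we bound $\gam_p$ from above. Take $\tau$ and $x$ from Proposition \ref{down}. Then
$\vp_\tau=R_k(1,g_1,\ldots,g_{p-1})$ with simple characters $g_j$, and $N\log t=o(t^2)$. Choose
increasing alphabets $y^j$ by Lemma \ref{point}. Bound $g_j(y^j)$ by Lemma \ref{schur}, with
$K=k_j\le N$ and $\kappa=1-1/N$. We find that, up to an error $o(t^2)$, $\log W(t)$ is at most
$$\cE(x,y)+\sum_j\Bigl(k_j\sum_a\log^+y^j_a
  -\frac12\sum_{a,b}\log(1-\kappa^2\hat y^j_a\hat y^j_b)\Bigr).$$
Replace the point mass at $(-1)^jy^j_a$ by the law of $(-1)^jy^j_ae^s$, where $s$ is uniform on
$[(a-1)/N^3,a/N^3]$, and call the resulting measure $\mu_j$. The distances between different
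points of $y^j$ can only increase. Each other term for a pair of points changes by $O(1/N)$, as
does each term $k_j\log^+y^j_a$. Each new diagonal term is $O(\log t)$. So the expression above
decreases by at most $O(N\log t)$. It increases if we then replace $\kappa$ by $1$. By
(\ref{split}),
\begin{align*}
 \log W(t)&\le\cE(x,\mu)+\sum_j\Bigl(k_j\int\log^+|z|\,d\mu_j
   +\sum_{c\geq1}\frac{Q_c(\mu_j)^2}{2c}\Bigr)+o(t^2)\\
 &\le\cS(\mu)-\frac12\sum_jQ_1(\mu_j)^2+o(t^2).
\end{align*}
Lemma \ref{green} now gives
$$1-\gam_p\ge\frac{256}{351\pi^2p^3}>\frac1{14p^3}.$$

\medskip
2) For the opposite bound, characters of defect zero are enough. Let $x$ consist of
$N:=\lceil t^{3/2}\rceil$ entries equal to $t/N$. The mass of $\mu^*_j$ is that of $\beta^x_j$ minus
twice the mass of $\beta^x_j$ outside $(-1,1)$, that is,
$$N\frac{p-j}p-\frac{2t}\pi\sin\theta_j+o(t).$$
Let $N_j$ be its integer part, and let $\mu_j$ be $\mu^*_j$ rescaled to have mass $N_j$. For large
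$t$, the numbers $k_j:=N_{j-1}-2N_j+N_{j+1}$ are positive and $O(t)$, and $N$ is admissible for $k$.
The rescaling changes $\cE$ by $O(N\log t)$.

Apply Theorem \ref{integral} to $s_{\rho_k}=R_k(1,\ldots,1)$. Choose the entries of $y^j$
independently with law $\mu_j/N_j$, and use Jensen's inequality as in the proof of Proposition
\ref{compare}. The estimates made there remain valid, because $\mu_j\le\beta_j^x$ and
$N_j\ge N/2p$. We get
$$\log s_{\rho_k}(x)\ge\cE(x,\mu^*)-O(N\log t).$$
By the hook-content formula, $s_{\rho_k}(x)\le e^{O(t^3/N)}\ex_t(s_{\rho_k})$, and $s_{\rho_k}$ is a
simple character. So $\log W(t)\ge\cE(x,\mu^*)-o(t^2)$.

We evaluate $\cE(x,\mu^*)$ by (\ref{split}), (\ref{moments}) and Lemma \ref{green}. The double
integral involving $\mu_0$ is $o(t^2)$, and
$\sum_j\sin\theta_{j-1}\sin\theta_j=\frac p2\cos\frac\pi p$. Hence
$$1-\gam_p\le\frac{4p}{\pi^2}\sum_{c\ge1}\frac{1-(-1)^c\cos(\pi/p)}{c\,(p^2c^2-1)^2}
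 \le\frac{8p\cos^2(\pi/2p)}{\pi^2(p^2-1)^2}\sum_{c\ge1}\frac1{c^5}.$$
The product formula for the cosine gives $\cos(\pi/2p)\le1-p^{-2}$. We conclude that
$1-\gam_p\le8\zeta(5)/(\pi^2p^3)<p^{-3}$.
\end{proof}

\begin{thebibliography}{KMT}

\bibitem[AE]{AE} A. Aggarwal and D. Elboim, On the maximal dimension of an irreducible
representation of the symmetric group, arXiv:2605.25995.

\bibitem[BB]{BB} M. Bertola and T. Bothner, Universality conjecture and results for a model of
several coupled positive-definite matrices, \emph{Comm. Math. Phys.} {\bf337} (2015).

\bibitem[BGS]{BGS} M. Bertola, M. Gekhtman and J. Szmigielski, The Cauchy two-matrix model,
\emph{Comm. Math. Phys.} {\bf287} (2009).

\bibitem[BK]{BK} J. Brundan and A. Kleshchev, On translation functors for general linear and
symmetric groups, \emph{Proc. London Math. Soc.} {\bf80} (2000).

\bibitem[CR]{CR} J. Chuang and R. Rouquier, Derived equivalences for symmetric groups and
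$\mathfrak{sl}_2$-categorification, \emph{Ann. of Math.} {\bf167} (2008).

\bibitem[CT]{CT} J. Chuang and K. M. Tan, Filtrations in Rouquier blocks of symmetric groups and
Schur algebras, \emph{Proc. London Math. Soc.} {\bf86} (2003).

\bibitem[D]{D} S. Donkin, On tilting modules for algebraic groups, \emph{Math. Z.} {\bf212} (1993).

\bibitem[G]{G} J. A. Green, \emph{Polynomial Representations of $\GL_n$}, Lecture Notes in Math.
830, Springer, 1980.

\bibitem[J]{J} J. C. Jantzen, \emph{Representations of Algebraic Groups}, 2nd ed., Amer. Math.
Soc., 2003.

\bibitem[KMT]{KMT} A. Kleshchev, L. Morotti and P. H. Tiep, Lower bounds for dimensions of
irreducible representations of symmetric groups, arXiv:1903.09853.

\bibitem[KM]{KM} A. Kleshchev and R. Muth, Schurifying quasi-hereditary algebras, arXiv:1810.02849.

\bibitem[LMT]{LMT} M. Larsen, G. Malle and P. H. Tiep, The largest irreducible representations of
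simple groups, \emph{Proc. London Math. Soc.} {\bf106} (2013); arXiv:1010.5628. Theorem numbers
refer to the version of October 2010.

\bibitem[LM]{LM} B. Leclerc and H. Miyachi, Some closed formulas for canonical bases of Fock
spaces, \emph{Represent. Theory} {\bf6} (2002).

\bibitem[LS]{LS} B. F. Logan and L. A. Shepp, A variational problem for random Young tableaux,
\emph{Adv. Math.} {\bf26} (1977).

\bibitem[M]{M} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford
Univ. Press, 1995.

\bibitem[R]{R} S. Rostam, Limit shape for regularisation of large partitions under the Plancherel
measure, arXiv:2302.07115.

\bibitem[T]{T} W. Turner, Rock blocks, \emph{Mem. Amer. Math. Soc.} {\bf202} (2009);
arXiv:0710.5462.

\bibitem[VK]{VK} A. M. Vershik and S. V. Kerov, Asymptotic of the largest and the typical
dimensions of irreducible representations of a symmetric group, \emph{Funct. Anal. Appl.} {\bf19}
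(1985).

\end{thebibliography}

\end{document}
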